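\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath, amsthm, amsfonts, amssymb}
\usepackage[bookmarks=false]{hyperref}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{letterthm}{Theorem}
\renewcommand{\theletterthm}{\Alph{letterthm}}
\newtheorem{lettercor}[letterthm]{Corollary}
\theoremstyle{definition}
\newtheorem{defs}[theo]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\sP}{\mathsf{P}}
\newcommand{\ovt}{\mathbin{\overline{\otimes}}}

\begin{document}

\title{Solidity of nonsingular Bernoulli crossed products}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
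We extend a theorem of Marrakchi from state preserving Bernoulli actions to all nonsingular ones. For any amenable von Neumann algebra $A_0$, any countable group $\Gamma$ and any faithful normal states $(\varphi_h)_{h\in\Gamma}$ satisfying Kakutani's condition, the crossed product $M=\big(\bigotimes_h (A_0,\varphi_h)\big)\rtimes\Gamma$ is solid relatively to the von Neumann algebras of the subgroups that preserve a normal product state. This determines exactly when $M$ is solid. In particular, $M$ is solid whenever $\cL(\Gamma)$ is. We also prove that every nonsingular Bernoulli action of every countable group is solid. This settles two open problems stated by Vaes and Verjans.
\end{abstract}

\maketitle

\section{Introduction}

A von Neumann algebra is \emph{solid} if each of its subalgebras with expectation is a direct sum of an amenable algebra and of non-amenable factors. The notion is due to Ozawa \cite{Oz04}, who established it for the von Neumann algebras of hyperbolic groups. In the same way, a nonsingular equivalence relation is \emph{solid} if each of its subrelations splits into an amenable part and countably many ergodic parts, and an action is solid if its orbit relation is. Probability measure preserving Bernoulli actions were shown to be solid by Ozawa for exact groups \cite{Oz06} and by Chifan and Ioana for all groups \cite{CI10}. Marrakchi \cite{Ma17} then treated the non-tracial case. For every amenable $A_0$ and every faithful normal state $\varphi_0$, he proved that $(A_0,\varphi_0)^{\ovt\Gamma}\rtimes\Gamma$ is solid relatively to $\cL(\Gamma)$.

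In these results the action preserves a state. We consider the general Bernoulli shift, where the state depends on the coordinate. Let $\Gamma$ act on a countable set $I$ and let $(\varphi_i)_{i\in I}$ be faithful normal states on $A_0$ which satisfy Kakutani's condition \cite{Ka48}
\begin{equation}\label{kakutani}
\forall g\in\Gamma,\quad \ell(g):=\sum_{i\in I}\|\varphi_{gi}^{1/2}-\varphi_i^{1/2}\|^2<\infty .
\end{equation}
The shift then defines an action of $\Gamma$ on $A=\bigotimes_{i\in I}(A_0,\varphi_i)$. It is called a \emph{nonsingular Bernoulli action} when $I=\Gamma$, and a \emph{generalized} one otherwise. For non-amenable groups, the study of these actions was begun by Vaes and Wahl \cite{VW18}.

Solidity has been proved for two families of such actions. Hasegawa, Isono and Kanda \cite[Theorem A]{HIK22} obtained it when $\Gamma$ is exact, $A_0=\C^2$ and each sum in \eqref{kakutani} has only finitely many non-zero terms. Vaes and Verjans \cite[Theorem C]{VV22} obtained it for $\Gamma=\Z*\Lambda$ and an abelian base, when $\varphi_h$ takes one of two values according to the last letter of $h$. For their family they also showed that the crossed product is solid relatively to $\cL(\Lambda)$. They stated two open problems \cite[Section 1]{VV22}. Is every nonsingular Bernoulli action solid? Is the crossed product solid whenever $\Gamma$ is biexact?

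We answer both questions positively, and we extend the full statement of \cite[Theorem A]{Ma17} to this setting. Since $\cL(\Gamma)\subset M=A\rtimes\Gamma$ need not be with expectation, it has to be replaced by a family of subalgebras. Take $I=\Gamma$. By a \emph{product state} on $A$ we mean a state $\psi=\bigotimes_h\psi_h$, where the $\psi_h$ are normal states on $A_0$, possibly not faithful, with $\sum_h\|\psi_h^{1/2}-\varphi_h^{1/2}\|^2<\infty$. Let $s_\psi\in A$ be its support and put
\[ \Gamma_\psi=\{g\in\Gamma\mid \forall h,\ \psi_{gh}=\psi_h\},\qquad L_\psi=s_\psi\cL(\Gamma_\psi). \]
Then $L_\psi$ is isomorphic to $\cL(\Gamma_\psi)$. It lies in the centralizer of $\psi\circ E_A$, so it is with expectation in $s_\psi Ms_\psi$. We denote by $\mathcal P$ the set of product states $\psi$ for which $\Gamma_\psi$ is non-amenable.

\begin{letterthm}\label{main}
Let $A_0$ be an amenable von Neumann algebra with separable predual, let $\Gamma$ be a countable group and let $M=\big(\bigotimes_{h\in\Gamma}(A_0,\varphi_h)\big)\rtimes\Gamma$ be the crossed product of any nonsingular Bernoulli action. Let $Q\subset 1_QM1_Q$ be a subalgebra with expectation such that $Q\nprec_M L_\psi$ for all $\psi\in\mathcal P$. Then $1_Q$ is a countable sum of projections $z_n\in\mathcal Z(Q)$ such that
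\begin{itemize}
\item $Qz_0$ is amenable;
\item $Qz_n$ is a full prime factor for $n\geq1$.
\end{itemize}
\end{letterthm}

When $\varphi_h=\varphi_0$ for all $h$, the only possible element of $\mathcal P$ is $\varphi_0^{\otimes\Gamma}$, and the statement is that of \cite[Theorem A]{Ma17}. We use this special case at the end of our proof. In general, Theorem \ref{main} gives a necessary and sufficient condition for solidity.

\begin{lettercor}\label{criterion}
Let $M=A\rtimes\Gamma$ be as in Theorem \ref{main}.
\begin{enumerate}
\item $M$ is solid if and only if $\cL(\Lambda)$ is solid for every subgroup $\Lambda<\Gamma$ on which $\ell$ is bounded. In particular, $M$ is solid if $\cL(\Gamma)$ is solid, for instance if $\Gamma$ is biexact.
\item If $A$ is diffuse and $M$ is a non-amenable factor, then $M$ is full and prime.
\end{enumerate}
\end{lettercor}

For subalgebras of $A$ we can handle generalized Bernoulli actions, under a hypothesis on the stabilizers $\Gamma_i$ which is sharp when the base is diffuse.

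\begin{letterthm}\label{action}
Let $A_0$ have separable predual, let $\Gamma\curvearrowright A=\bigotimes_{i\in I}(A_0,\varphi_i)$ be a generalized nonsingular Bernoulli action and let $M=A\rtimes\Gamma$. Suppose that $A\rtimes\Gamma_i$ is amenable for all $i\in I$, as happens when $A_0$ and the groups $\Gamma_i$ are amenable. Then $B'\cap1_BM1_B$ is amenable for every diffuse subalgebra with expectation $B\subset1_BA1_B$. If $A_0$ is diffuse, the converse also holds.
\end{letterthm}

The case $I=\Gamma$ of the next corollary, with $\mathcal R_0$ trivial, says that all nonsingular Bernoulli actions are solid. Those whose orbit relation is ergodic and non-amenable are therefore strongly ergodic.

\begin{lettercor}\label{equivalence}
Let a countable group $\Gamma$ act on a countable set $I$ with amenable stabilizers. Let $(\mu_i)_{i\in I}$ be equivalent probability measures on a standard Borel space $X_0$ such that the shift action on $X=\prod_i(X_0,\mu_i)$ is nonsingular. Let $\mathcal R_0$ be an amenable nonsingular countable equivalence relation on $X_0$, and let $\mathcal R$ be the relation on $X$ generated by $\Gamma$ and by the copies of $\mathcal R_0$ in each coordinate. Then every subequivalence relation $\cS\subset\mathcal R$ admits a countable partition of $X$ into invariant sets $X_{(n)}$ such that
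\begin{itemize}
\item $\cS$ is amenable on $X_{(0)}$;
\item $\cS$ is strongly ergodic and prime on $X_{(n)}$ for $n\geq1$.
\end{itemize}
\end{lettercor}

As in \cite{CI10,Ma17}, the basic tool is Popa's spectral gap principle \cite{Po08}. There are two new ingredients. The first is a deformation which exchanges a sparse random set of coordinates with independent copies. This is the familiar coupling behind the noise operator, and a relative of the deformations of \cite{Po06,Io07}. It takes place in algebras which need not have a normal expectation onto $M$, but the defect vanishes with the density of the random set. This yields Theorem \ref{action}. The second is Theorem \ref{cocycle}, which locates the subalgebras whose center does not embed into $A$ by means of an affine isometric action on a multiple of $\ell^2(\Gamma)$. For proper affine actions, results of this kind are due to Peterson \cite{Pe09} and, for non-tracial crossed products, to Kumar and Wirth \cite{KW26}. Our actions are not proper. We show instead that they are amenable with respect to every non-atomic quasi-invariant measure.

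Section 2 collects background material. Section 3 adapts the formal properties of relative solidity from \cite{Ma17} to families of subalgebras. Section 4 contains the spectral gap argument, and Section 5 deals with affine isometric actions. The results above are proved in Section 6.

\tableofcontents

\section{Preliminaries}

Groups are countable and the von Neumann algebras under study have separable predual. A subalgebra $Q\subset M$ has its own unit $1_Q$. It is \emph{with expectation} if it is the range of a faithful normal conditional expectation on $1_QM1_Q$. Such an expectation gives an inclusion of $Q$-$Q$-bimodules $L^2(Q)\subset L^2(M)$. We write $Q^c=Q'\cap1_QM1_Q$. If $Q$ is with expectation, so are $Q^c$, $Q\vee Q^c$, and $eQe$ for every projection $e$ in $Q$ or in $Q^c$ \cite[Section 2]{Ma17}. A diffuse von Neumann algebra has a unital diffuse abelian subalgebra with expectation \cite[Lemma 2.1]{HU16a}. An automorphism and its standard implementation on $L^2$ are denoted by the same letter.

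A vector $\eta$ of a bimodule is \emph{$Q$-central} if $1_Q\eta=\eta$ and $x\eta=\eta x$ for all $x\in Q$.

\begin{lem}\label{central}
Let a diffuse algebra $Q$ act normally on the left on $\cH_1$ and on the right on $\cH_2$. Then $\cH_1\otimes\cH_2$ has no non-zero $Q$-central vector.
\end{lem}
\begin{proof}
View such a vector as a Hilbert--Schmidt operator $T:\overline{\cH_2}\to\cH_1$. Then $TT^*$ commutes with $Q$. Its eigenspace for a non-zero eigenvalue is a finite dimensional normal representation of $Q$, which is impossible.
\end{proof}

\subsection*{Amenability}
Amenability passes to corners, amplifications, commutants, subalgebras with expectation and closures of increasing unions. An algebra is \emph{properly non-amenable} if it has no non-zero amenable direct summand. An $M$-$M$-bimodule is \emph{weakly coarse} if the corresponding representation of $M\otimes_{\mathrm{alg}}M^{\mathrm{op}}$ is continuous for the minimal tensor norm. We use two classical characterizations. A von Neumann algebra $P\subset B(\cH)$ is amenable if and only if the product map $P\otimes_{\mathrm{alg}}P'\to B(\cH)$ is continuous for the minimal norm \cite{Co76,EL77}. It is amenable if and only if there is a completely bounded projection from $B(\cH)$ onto $P$ \cite{Pi93,CS94}.

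\subsection*{Popa's intertwining theory}
Let $Q,N\subset M$ be subalgebras with expectation. Following \cite{Po06,HI17}, we write $Q\prec_MN$ if there are projections $p\in Q$ and $q\in N$, a unital normal $*$-morphism $\vartheta:pQp\to qNq$ whose range is with expectation, and a non-zero $v\in qMp$ such that $\vartheta(x)v=vx$ for all $x\in pQp$. We can and will take $v$ to be a partial isometry. If $eQe\prec_MN$ for a projection $e$ in $Q$ or $Q^c$, then $Q\prec_MN$. When $Q$ is abelian and $D=\vartheta(Qp)$, the intertwining relation gives
\begin{equation}\label{commutants}
v^*v\in Q^c,\qquad vv^*\in D^c,\qquad vQ^cv^*=vv^*D^cvv^*.
\end{equation}

\begin{theo}[{\cite[Lemma 4.8 and Theorem 4.3]{HI17}}]\label{HI}
Let $Q,N\subset M$ be subalgebras with expectation, and fix a faithful normal conditional expectation $E_N$ onto $N$.
\begin{enumerate}
\item If $Q\prec_MN$, then $Q_0\prec_MN$ for every unital subalgebra with expectation $Q_0\subset Q$.
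\item Suppose that $Q$ is finite. Then $Q\nprec_MN$ if and only if there is a net $w_k\in\cU(Q)$ such that $E_N(xw_ky^*)\to0$ $*$-strongly for all $x,y\in1_NM1_Q$. To obtain $Q\nprec_M N$, it is enough to have this for $x,y$ in a dense subspace.
\end{enumerate}
\end{theo}

\subsection*{Crossed products and their bimodules}
Let $\sigma:\Gamma\curvearrowright A$ be any action, $M=A\rtimes\Gamma$ and $H=L^2(A)$. Let $M_0$ be the linear span of the $Au_g$. We realize $L^2(M)$ as $H\otimes\ell^2(\Gamma)$ and call $H\otimes\delta_g$ the \emph{fiber} over $g$. For $\eta=(\eta_g)_g$ and $a\in A$,
\[ (a\eta)_g=a\eta_g,\quad(u_h\eta)_g=\sigma_h(\eta_{h^{-1}g}),\quad(\eta a)_g=\eta_g\sigma_g(a),\quad(\eta u_h)_g=\eta_{gh^{-1}}. \]
We identify $H$ with the fiber over the neutral element.

Given a unitary representation $\pi$ of $\Gamma$ on $K$, we make $L^2(M)\otimes K$ into an $M$-$M$-bimodule. On the left $au_g$ acts by $au_g\otimes\pi_g$, and on the right $M$ acts on the first factor. For instance, given another action $\Gamma\curvearrowright B$, the $M$-$M$-bimodule $L^2((A\ovt B)\rtimes\Gamma)$ is $L^2(M)\otimes L^2(B)$. No invariant state on $B$ is needed for this.

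\begin{lem}\label{coarse}
Suppose that $\Gamma$ acts on a countable set $J$, that $K=\bigoplus_{j\in J}K_j$ with $\pi_gK_j=K_{gj}$, and that $A\rtimes\Gamma_j$ is amenable for all $j$. Then the left action of $M$ on $L^2(M)\otimes K$ takes values in an amenable subalgebra $\mathcal B\subset M\ovt B(K)$. In particular, this bimodule is weakly coarse.
\end{lem}
\begin{proof}
We may assume that all $K_j$ are non-zero. The left action and $1\otimes\ell^\infty(J)$ generate a copy $\mathcal B$ of $(A\ovt\ell^\infty(J))\rtimes\Gamma$. This is the direct sum, over the orbits in $J$, of the algebras $(A\rtimes\Gamma_j)\ovt B(\ell^2(\Gamma/\Gamma_j))$. Hence $\mathcal B$ is amenable, and the right action takes values in $\mathcal B'$.
\end{proof}

\section{Relative solidity}

The arguments of this section are those of \cite[Propositions 3.3 and 3.5]{Ma17}. We include them because we need them for families of non-unital subalgebras.

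\begin{defs}
An \emph{obstruction} in $M$ is a non-zero subalgebra with expectation which is properly non-amenable and has diffuse center. Let $\mathcal N$ be a family of subalgebras with expectation. We call $M$ \emph{solid relatively to} $\mathcal N$ if every obstruction $Q$ satisfies $Q\prec_MN$ for some $N\in\mathcal N$.
\end{defs}

Thus $M$ is solid exactly when it contains no obstruction. For a single unital subalgebra, the definition is equivalent to \cite[Definition 3.2]{Ma17}. We will use the following result.

\begin{theo}[{\cite[Theorem A]{Ma17}}]\label{marrakchi}
Let $B_0$ be an amenable von Neumann algebra with a faithful normal state $\psi_0$ and let $\Lambda$ be a countable group. Then $(B_0,\psi_0)^{\ovt\Lambda}\rtimes\Lambda$ is solid relatively to $\cL(\Lambda)$.
\end{theo}

\begin{lem}\label{transfer}
Let $L\subset N\subset M$ be subalgebras with expectation such that $N$ is solid relatively to $L$. If $Q\subset M$ is an obstruction and $Q\prec_MN$, then $Q\prec_ML$.
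\end{lem}
\begin{proof}
Take $p,q,\vartheta,v$ witnessing $Q\prec_MN$. The smallest projection of $N$ above $vv^*$ commutes with the range of $\vartheta$. After cutting by it, we have $yv\neq0$ for every non-zero $y\in Nq$. The range of $\vartheta$ is a normal quotient of $pQp$, so it is an obstruction in $N$. Hence it embeds into $L$, by means of a projection $\vartheta(p')$, a morphism $\vartheta'$ and a non-zero $v'\in N\vartheta(p')$, where $p'\in pQp$ is a projection. The morphism $\vartheta'\circ\vartheta$ on $p'Qp'$ and the element $v'v\neq0$ show that $Q\prec_ML$.
\end{proof}

A finite subalgebra with expectation $L\subset M$ is \emph{absorbing} if $B^c\subset L$ for every diffuse subalgebra $B\subset L$.

\begin{prop}\label{fullprime}
Suppose that $M$ is solid relatively to a family $\mathcal N$ of finite absorbing subalgebras. Let $Q\subset M$ be a subalgebra with expectation such that $Q\nprec_ML$ for all $L\in\mathcal N$. Then $Q$ is a direct sum of an amenable algebra and of full prime factors.
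\end{prop}
\begin{proof}
No direct summand of $Q$ is an obstruction. So $Q$ is a direct sum of an amenable algebra and of non-amenable factors. Let $P$ be one of these factors. It embeds into no $L\in\mathcal N$.

Suppose that $P=P_1\ovt P_2$, with $P_1$ non-amenable and $P_2$ diffuse. Choose a unital diffuse abelian $B\subset P_2$ with expectation. Since $P_1\ovt B$ is an obstruction, Theorem \ref{HI}(1) gives $P_1\prec_ML$ for some $L\in\mathcal N$, say through $p,\vartheta,v$. Absorption, applied to the range of $\vartheta$, gives $vP_1^cv^*\subset L$. In particular $vv^*\in L$, so $vP_1v^*\subset L$. Now $v^*v=pe$ for a projection $e\in P_1^c$, and $vxyv^*=(vxv^*)(vyv^*)$ for $x\in P_1$, $y\in P_1^c$. Thus $v(P_1\vee P_1^c)v^*\subset L$, and $P_1\vee P_1^c\prec_ML$. Theorem \ref{HI}(1) gives the contradiction $P\prec_ML$. Hence $P$ is prime.

Suppose that $P$ is not full. By \cite[Theorem 3.1]{HU16b}, there is a decreasing sequence of unital diffuse abelian subalgebras $B_j\subset P$ with expectation such that $P=\bigvee_j(B_j'\cap P)$. After dropping finitely many terms, $B_1'\cap P$ is non-amenable. One of its direct summands is then an obstruction, so $B_1\prec_ML$ for some $L\in\mathcal N$, say through $p,\vartheta,v$. For each $j$, the set $vB_j^cv^*$ commutes with the diffuse algebra $\vartheta(B_jp)$, so it lies in $L$. Put $R=\bigvee_jB_j^c$. Then $v^*v\in R$ and $vRv^*\subset L$. Also $R$ is with expectation, being invariant under the modular group of a faithful normal state on $1_PM1_P$ whose centralizer contains $B_1$. Hence $R\prec_ML$, and again $P\prec_ML$, a contradiction.
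\end{proof}

\section{Spectral gap rigidity without an invariant state}

We give a form of Popa's argument \cite{Po08} in which the ambient algebra varies and $M$ need not be with expectation in it. Let $M=A\rtimes\Gamma$ be any crossed product.

\begin{defs}
An \emph{asymptotic deformation} of $M$ consists, for each $t\in(0,1)$, of an action $\beta^t:\Gamma\curvearrowright B_t$, a unit vector $\Omega_t\in L^2(B_t)$ and an automorphism $\theta_t$ of $M_t=(A\ovt B_t)\rtimes\Gamma$, with the following property. Define isometries $R_t,W_t:L^2(M)\to L^2(M_t)$ by $R_t\eta=\eta\otimes\Omega_t$ and $W_t=\theta_t\circ R_t$. Then, for all $g\in\Gamma$ and $\eta\in L^2(M)$,
\[ \lim_{t\to0}\|\beta^t_g(\Omega_t)-\Omega_t\|=0\quad\text{and}\quad\lim_{t\to0}\|W_t\eta-R_t\eta\|=0. \]
\end{defs}

\begin{theo}\label{gap}
Consider an asymptotic deformation of $M$ and an abelian subalgebra $C\subset M$. Suppose that $C\subset A$, or that all the vectors $\Omega_t$ are $\Gamma$-invariant.
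\begin{enumerate}
\item For all $x\in M$ and $\eta\in L^2(M)$,
\[ \lim_{t\to0}\sup_{w\in\cU(C)}\|W_t(x\eta w)-xW_t(\eta w)\|=0. \]
\item Let $p_t$ be the projection onto a weakly coarse $M$-$M$-subbimodule of $L^2(M_t)$. Let $P\subset M$ be a properly non-amenable subalgebra with expectation such that all vectors of $L^2(P)\subset L^2(M)$ are $C$-central. Then, for all $\eta\in L^2(P)$,
\[ \lim_{t\to0}\sup_{w\in\cU(C)}\|p_tW_t(\eta w)\|=0. \]
\end{enumerate}
\end{theo}
\begin{proof}
The map $R_t$ is right $M$-modular. Let $\xi\in H$ be the square root of a faithful normal state on $A$. Then $\|xR_t\xi\|=\|x\xi\|$ for $x\in M$. So $x\xi\mapsto xR_t\xi$ extends to a left $M$-modular isometry $R_t'$ on $L^2(M)$. We have
\[ \|(R_t'-R_t)(au_g\xi)\|\leq\|a\|\,\|\beta^t_g(\Omega_t)-\Omega_t\|, \]
so $R'_t-R_t\to0$ pointwise. Since $W_t$ is asymptotic to both maps,
\begin{equation}\label{bimodular}
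\|W_t(x\eta)-xW_t(\eta)\|\to0\quad\text{and}\quad\|W_t(\eta x)-W_t(\eta)x\|\to0
\end{equation}
for all $x\in M$ and $\eta\in L^2(M)$.

Under either hypothesis, $R_t$ is left $C$-modular. Therefore
\[ W_t(\eta w)=W_t(\eta)\theta_t(w)\quad\text{and}\quad W_t(w\eta)=\theta_t(w)W_t(\eta) \]
for $w\in C$. The left and right actions of $M_t$ commute, so \eqref{bimodular} implies (1). In the same way,
\begin{equation}\label{rightuniform}
\lim_{t\to0}\sup_{w\in\cU(C)}\|W_t(w\eta x)-W_t(w\eta)x\|=0.
\end{equation}

Suppose that (2) fails. Then there are $t_n\to0$ and $w_n\in\cU(C)$ such that the contractions
\[ T_n:L^2(P)\to p_{t_n}L^2(M_{t_n}),\qquad T_n\eta=p_{t_n}W_{t_n}(\eta w_n)=p_{t_n}W_{t_n}(w_n\eta), \]
satisfy $T_n^*T_n\to T\neq0$ weakly. Let $\pi$ and $\pi_n$ be the representations of $P\otimes_{\mathrm{alg}}P^{\mathrm{op}}$ on the source and the target of $T_n$. By (1) and \eqref{rightuniform}, $\pi_n(k)T_n-T_n\pi(k)\to0$ pointwise for every $k$. Hence $T_n^*\pi_n(k)T_n\to T\pi(k)$ weakly. Taking adjoints shows that $T$ commutes with the range of $\pi$, so $T\in\mathcal Z(P)$. Moreover $\|T\pi(k)\|\leq\|k\|_{\min}$. Choose $\varepsilon>0$ with $z=1_{[\varepsilon,1]}(T)\neq0$. Then the $Pz$-$Pz$-bimodule $L^2(Pz)$ is weakly coarse. So $Pz$ is amenable, a contradiction.
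\end{proof}

Uniform convergence produces intertwiners by the usual convexity argument.

\begin{lem}\label{convex}
Let $C$ be a subalgebra of a von Neumann algebra $\widetilde M$, let $\theta\in\mathrm{Aut}(\widetilde M)$ and let $\zeta_0\in L^2(\widetilde M)$ be a non-zero $C$-central vector. Suppose that $\|\theta(\zeta_0w)-\zeta_0w\|\leq\frac12\|\zeta_0\|$ for all $w\in\cU(C)$. Then there is a non-zero $\zeta\in L^2(\widetilde M)1_C$ with $\theta(w)\zeta=\zeta w$ for all $w\in C$.
\end{lem}
\begin{proof}
The maps $\zeta\mapsto\theta(w)\zeta w^*$ form a unitary representation of $\cU(C)$ on $\theta(1_C)L^2(\widetilde M)1_C$. The vectors $\theta(w\zeta_0)w^*$ form an orbit, which stays within distance $\frac12\|\zeta_0\|$ of $\zeta_0$. Take for $\zeta$ the element of least norm in its closed convex hull.
\end{proof}

\section{Affine isometric actions}

In this section $E_0$ is a separable real Hilbert space, $E=\ell^2(\Gamma,E_0)$, and $\lambda$ is the representation of $\Gamma$ on $E$ by left translation. We fix a cocycle $c:\Gamma\to E$, so that $c(gh)=c(g)+\lambda_gc(h)$. It defines an affine isometric action $gx=\lambda_gx+c(g)$. The stabilizer of $x\in E$ is denoted by $\Gamma_x$.

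\subsection*{Amenability of non-atomic measures}
The next proposition says that the action is amenable in Zimmer's sense for every non-atomic quasi-invariant measure. Two distinct points of $E$ determine a probability measure on $\Gamma$. The task is thus to attach to each point a random second point, in an almost equivariant way. We do so by rescaling a kernel to make it doubly stochastic, as Sinkhorn did for matrices \cite{Si64}. The existence of the rescaling is classical, by a contraction argument going back to Birkhoff \cite{Bi57}.

\begin{prop}\label{sinkhorn}
Let $\nu$ be a non-atomic quasi-invariant Borel probability measure on $E$. There are Borel maps $b_n:E\to\mathrm{Prob}(\Gamma)$ such that
\[ \forall g\in\Gamma,\quad\int\|g\,b_n(x)-b_n(gx)\|_1\,d\nu(x)\to0. \]
\end{prop}
\begin{proof}
Put $d(s)=1-e^{-s^2}$ and $k_n(x,y)=\exp(-n\,d(\|x-y\|))$. This kernel is $\Gamma$-invariant and $e^{-n}\leq k_n\leq1$. It is positive definite, being a power series with positive coefficients in $e^{-\|x-y\|^2}$. Let $K_nf(x)=\int k_n(x,y)f(y)\,d\nu(y)$.

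\smallskip
\emph{\textsc{Step 1} - There is a bounded Borel function $f_n>0$ with $f_nK_nf_n=1$.}

The bounded real Borel functions modulo constants form a Banach space for the norm $\operatorname{osc}(a)=\sup a-\inf a$. On this space let $\Psi(a)=-\log K_n(e^a)$. With $a_s=(1-s)a_0+sa_1$, we have
\[ \Psi(a_0)(x)-\Psi(a_1)(x)=\int_0^1\!\!\int(a_1-a_0)\,d\rho_{s,x}\,ds, \]
where $\rho_{s,x}$ is the probability measure proportional to $k_n(x,\cdot)e^{a_s}\nu$. It dominates $e^{-n}$ times the probability measure proportional to $e^{a_s}\nu$, which does not depend on $x$. So $\Psi$ is $(1-e^{-n})$-Lipschitz and has a fixed point $a$. The function $e^aK_n(e^a)$ is constant, and a multiple of $e^a$ is the required $f_n$.

For a positive $a\in L^1(\nu)$, let $[a]$ denote the measure
\[ a(x)k_n(x,y)a(y)\,d\nu(x)\,d\nu(y) \]
on $E\times E$. Both marginals of $m_n=[f_n]$ are equal to $\nu$.

\smallskip
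\emph{\textsc{Step 2} - For $F\in L^2(\nu)$, we have $\int|F(x)-F(y)|^2\,dm_n\to0$.}

Fix $\varepsilon>0$. If $U$ is a Borel set of diameter at most $\varepsilon$, then $1\geq m_n(U\times U)\geq e^{-nd(\varepsilon)}(\int_Uf_n\,d\nu)^2$. For two such sets $U,V$ at distance at least $2\varepsilon$, it follows that
\[ m_n(U\times V)\leq e^{-n(d(2\varepsilon)-d(\varepsilon))}\to0. \]
Finitely many sets of diameter at most $\varepsilon$ cover $E$ up to arbitrarily small $\nu$-measure. Hence $m_n\{\|x-y\|>4\varepsilon\}\to0$. This proves the claim for bounded Lipschitz functions $F$. The general case follows by density, because the marginals of $m_n$ are fixed.

\smallskip
\emph{\textsc{Step 3} - For $g\in\Gamma$ and $r=dg_*\nu/d\nu$, we have $\|g_*m_n-r(x)m_n\|\to0$.}

Put $a=r\cdot(f_n\circ g^{-1})$ and $a'=\sqrt r\,f_n$. Then $g_*m_n=[a]$ and $[a']=\sqrt{r(x)r(y)}\,m_n$. By Cauchy--Schwarz and Step 2, $[a']$ has mass at most $1$ and
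\[ \varepsilon_n:=\|[a']-r(x)m_n\|\to0. \]
Let $h=(a-a')/(a+a')$ and $\overline m=[(a+a')/2]$. Then $|h|\leq1$, and $\overline m$ is symmetric. Since $k_n$ is positive definite, the mass of $[\,\cdot\,]$ is a convex function, so $\overline m$ has mass at most $1$. A direct computation gives
\[ [a]-[a']=2(h(x)+h(y))\,\overline m. \]
The measures $[a]$ and $r(x)m_n$ have the same first marginal $r\nu$. Therefore
\[ \int(h(x)+h(y))^2\,d\overline m=\int h(x)\,d([a]-[a'])=\int h(x)\,d(r(x)m_n-[a'])\leq\varepsilon_n. \]
By Cauchy--Schwarz, $\|[a]-[a']\|\leq2\sqrt{\varepsilon_n}$, and the claim follows.

\smallskip
\emph{\textsc{Step 4} - Conclusion.}

For $x\neq y$ define $b(x,y)\in\mathrm{Prob}(\Gamma)$ by $b(x,y)(h)=\|x_h-y_h\|^2/\|x-y\|^2$. This map is equivariant. As $\nu$ has no atom, we can define
\[ b_n(x)=\int b(x,y)f_n(x)k_n(x,y)f_n(y)\,d\nu(y)\in\mathrm{Prob}(\Gamma). \]
Then $\int\|g\,b_n(g^{-1}x)-b_n(x)\|_1\,r(x)\,d\nu(x)\leq\|g_*m_n-r(x)m_n\|$, which tends to $0$.
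\end{proof}

\subsection*{Intertwining into a stabilizer}

\begin{theo}\label{cocycle}
Let $\Gamma\curvearrowright A$ be any action on an amenable von Neumann algebra and let $M=A\rtimes\Gamma$. Let $Q\subset M$ be an obstruction such that $\mathcal Z(Q)\nprec_MA$. Then $Q\prec_MA\rtimes\Gamma_x$ for some $x\in E$.
\end{theo}
\begin{proof}
Put $Z=\mathcal Z(Q)$ and $q=1_Q$. Let $\xi\in L^2(Q)\subset L^2(M)$ be the square root of a faithful normal state on $Q$, so that $\overline{M\xi}=L^2(M)q$. Bounded functions on $\Gamma$ act fiberwise on $L^2(M)$. Let $\chi_\rho$ be the indicator function of $\{g\mid\|c(g)\|\leq\rho\}$. We will construct a covariant spectral measure on $E$, acting on an $M$-$Q$-subbimodule of $L^2(M)$, and show that it has an atom.

\smallskip
\emph{\textsc{Step 1} - The Gaussian deformation.}

We use the deformation of \cite{Si11,PS12}. Let $(B,\tau)$ be the abelian algebra generated by unitaries $\gamma(y)$, $y\in E$, with $\gamma(y+y')=\gamma(y)\gamma(y')$ and $\tau(\gamma(y))=e^{-\|y\|^2}$. The group $\Gamma$ acts on $B$ by $\gamma(y)\mapsto\gamma(\lambda_gy)$. Let $\theta_t$ be the automorphism of $\widetilde M=(A\ovt B)\rtimes\Gamma$ which fixes $A\ovt B$ and sends $u_g$ to $\gamma(tc(g))u_g$. On the fiber of $L^2(\widetilde M)$ over $g$, it is multiplication by $\gamma(tc(g))$. With $B_t=B$ and the invariant vector $\Omega_t=1$, this is an asymptotic deformation.

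The representation $L^2(B)\ominus\C$ is contained in $\bigoplus_{n\geq1}E_\C^{\otimes n}$. Decomposing the first tensor factor along $\Gamma$, we can apply Lemma \ref{coarse} with $J=\Gamma$. So $L^2(M)\otimes(L^2(B)\ominus\C)$ is weakly coarse. The projection $p$ onto it satisfies
\[ \|pW_t\eta\|^2=\sum_g\big(1-e^{-2t^2\|c(g)\|^2}\big)\|\eta_g\|^2\geq\tfrac12\|W_t\eta-\eta\otimes1\|^2. \]
By Theorem \ref{gap}, for $\eta=\xi w$ this tends to $0$ uniformly in $w\in\cU(Z)$. It follows first that
\begin{equation}\label{tight}
\lim_{\rho\to\infty}\sup_{w\in\cU(Z)}\|(1-\chi_\rho)(\xi w)\|=0.
\end{equation}
Secondly, Lemma \ref{convex} applies for some $t>0$. Replacing $c$ by $tc$ does not change the family of stabilizers, so we may assume that $t=1$. With $\theta=\theta_1$, we obtain a non-zero $\zeta\in L^2(\widetilde M)q$ such that
\begin{equation}\label{intertwiner}
\forall w\in Z,\quad\theta(w)\zeta=\zeta w.
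\end{equation}

\smallskip
\emph{\textsc{Step 2} - A spectral measure at infinity.}

Since $Z\nprec_MA$, Theorem \ref{HI}(2) and separability give a sequence $w_n\in\cU(Z)$ such that
\begin{equation}\label{escape}
\forall\eta\in L^2(M),\ \forall g\in\Gamma,\quad\|(w_n\eta)_g\|\to0.
\end{equation}
Fix a free ultrafilter $\omega$. The algebra $M$ acts on both sides of the Hilbert space ultrapower of $L^2(M)$, though not normally. Let $\cH$ be the closed subspace of the vectors $(\eta_n)_\omega$ such that
\[ \forall g\in\Gamma,\ \lim_{n\to\omega}\|(\eta_n)_g\|=0\quad\text{and}\quad\lim_{\rho\to\infty}\lim_{n\to\omega}\|(1-\chi_\rho)\eta_n\|=0. \]
It is invariant under $\ell^\infty(\Gamma)$ and under both actions of $M_0$. The formula $S\eta=(\eta w_n)_\omega$ defines an $M$-$Q$-bimodular isometry on $L^2(M)q$. By \eqref{tight} and \eqref{escape}, $S\xi\in\cH$. Since $M_0\xi$ is dense, the range of $S$ lies in $\cH$.

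Let $\mathcal C$ be the $C^*$-algebra of bounded functions on $E$ which are weakly continuous on every ball. For $f\in\mathcal C$, let $\sP(f)$ be multiplication by $f\circ c\in\ell^\infty(\Gamma)$ on $\cH$. It commutes with both actions of $A$, and
\begin{equation}\label{covariant}
u_g\sP(f)u_g^*=\sP(f\circ g^{-1}).
\end{equation}
For fixed $h$, the vector $c(gh)-c(g)=\lambda_gc(h)$ tends weakly to $0$ as $g\to\infty$. Balls are weakly compact, so $f(c(gh))-f(c(g))\to0$ as $g\to\infty$ with $\|c(g)\|\leq\rho$. By the definition of $\cH$, it follows that $\sP(f)$ commutes with the right action of $M_0$.

On $\chi_\rho\cH$, the representation $\sP$ factors through the continuous functions on the ball of radius $\rho$, which is compact and metrizable for the weak topology. It is therefore given by a spectral measure on this ball. These measures are compatible as $\rho$ grows, and they define a Borel spectral measure on $E$, still denoted by $\sP$. As $\mathcal C$ generates the Borel $\sigma$-algebra, its values belong to $\sP(\mathcal C)''$.

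\smallskip
\emph{\textsc{Step 3} - The range of $S$ contains a non-zero $\sP$-invariant subspace.}

For $\zeta'\in L^2(M)\otimes L^2(B)$ and $y\in E$, let $\zeta'[y]\in L^2(M)$ be the partial inner product of $\zeta'$ with $\gamma(y)$. Put $\epsilon_y(x)=\exp(2\langle x,y\rangle-\|y\|^2)$. We claim that for all $\zeta'$, $y$ and $\rho$,
\begin{equation}\label{key}
\big\|\chi_\rho\cdot\theta(w_n\zeta')[y]-\chi_\rho(\epsilon_y\circ c)\cdot\theta(w_n\zeta')[0]\big\|\to0.
\end{equation}
The expression is linear in $\zeta'$ and bounded uniformly in $n$. So we may assume that $\zeta'=\eta\otimes\gamma(y')$, with $\eta$ in the fiber over some $h$. Then
\begin{align*}
\big(\theta(w_n\zeta')[y]\big)_g&=\exp\big(-\|c(g)+\lambda_{gh^{-1}}y'-y\|^2\big)\,(w_n\eta)_g\\
&=\exp\big(2\langle\lambda_{gh^{-1}}y',y\rangle\big)\,\epsilon_y(c(g))\,\big(\theta(w_n\zeta')[0]\big)_g.
\end{align*}
The first factor of the last line tends to $1$ as $g\to\infty$, and \eqref{key} follows from \eqref{escape}.

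Take $\zeta'=\theta^{-1}(\zeta)$. By \eqref{intertwiner}, $\theta(w_n\zeta')[y]=\zeta[y]w_n$. Put $\eta_0=S(\zeta[0])$ and $\nu_0=\langle\sP(\cdot)\eta_0,\eta_0\rangle$. Then \eqref{key} reads $\chi_\rho S(\zeta[y])=\sP(\epsilon_y)\chi_\rho\eta_0$. Letting $\rho\to\infty$, we get $\epsilon_y\in L^2(\nu_0)$ and
\[ \forall y\in E,\quad S(\zeta[y])=\sP(\epsilon_y)\eta_0. \]
The functions $\epsilon_y$ are total in $L^2(\nu_0)$. Indeed, if $f$ is orthogonal to all of them, the entire functions $z\mapsto\int f(x)e^{z\langle x,y\rangle}d\nu_0(x)$ vanish on $\R$. So the Fourier transform of $f\nu_0$ vanishes, and $f=0$. Hence the closed span of the vectors $S(\zeta[y])$ is the cyclic subspace of $\eta_0$ for $\sP$. It is non-zero because $\zeta\neq0$ and the $\gamma(y)$ are total in $L^2(B)$.

\smallskip
\emph{\textsc{Step 4} - A spectral measure on a subbimodule of $L^2(M)$.}

Let $\cK$ be the set of $\eta\in L^2(M)q$ such that $\sP(\mathcal C)S\eta$ is contained in the range of $S$. This closed subspace is non-zero by Step 3, and $S\cK$ is $\sP$-invariant. By \eqref{covariant}, $\cK$ is invariant under the left action of $M_0$, hence of $M$.

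For $x,y\in M$ we have
\[ \|S(x\xi)y\|=\lim_{n\to\omega}\|xw_n\xi y\|\leq\|x\|\,\|\xi y\|. \]
So, for every $\eta'$ in the range of $S$, the map $y\mapsto\eta'y$ is $*$-strongly continuous on bounded subsets of $M$. Let $\eta\in\cK$ and $f\in\mathcal C$. Both $S\eta$ and $\sP(f)S\eta$ are in the range of $S$. By Kaplansky's theorem, the identity
\[ \sP(f)\big((S\eta)y\big)=\big(\sP(f)S\eta\big)y \]
extends from $y\in M_0$ to $y\in M$. Taking $y\in Q$ shows that $\cK Q\subset\cK$.

Thus $\cK=L^2(M)r$ for a non-zero projection $r\in Q^c$. From now on we view $\sP$, through $S$, as a spectral measure acting on $\cK$. It satisfies \eqref{covariant} and commutes with the left action of $A$ and the right action of $Q$. Let $N$ be the algebra of elements of $rMr$ whose right action commutes with $\sP$. It contains $Qr$ as a unital subalgebra with expectation.

\smallskip
\emph{\textsc{Step 5} - The measure $\sP$ has an atom.}

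Suppose not. Let $\nu$ be a probability measure with the same null sets as $\sP$. It is quasi-invariant and non-atomic, so we have maps $b_n$ as in Proposition \ref{sinkhorn}. Write $b_{n,h}(x)=b_n(x)(h)$. Let $\mathcal A\subset B(\cK)$ be the commutant of $A$ and $\sP$. It is amenable, being the fixed point algebra of an abelian group of unitaries in the amenable algebra $A'$. For $T\in\mathcal A$, put
\[ \Phi_n(T)=\sum_{h\in\Gamma}\sP(b_{n,h})\,u_hTu_h^*\in\mathcal A. \]
These maps are unital and completely positive, and they fix $\mathcal A\cap\{u_g\}'=N^{\mathrm{op}}$. For a self-adjoint contraction $T$, the operator $u_g\Phi_n(T)u_g^*-\Phi_n(T)$ lies between $\pm\sP(\delta_n)$, where $\delta_n(x)=\|g\,b_n(g^{-1}x)-b_n(x)\|_1$. Since $\sP(\delta_n)\to0$ strongly, any pointwise weak limit point of $(\Phi_n)$ is a conditional expectation from $\mathcal A$ onto $N^{\mathrm{op}}$. So $N$ is amenable, and so is $Qr$. This is impossible, since $Q$ is properly non-amenable.

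\smallskip
\emph{\textsc{Step 6} - Conclusion.}

Let $x$ be an atom, $\Lambda=\Gamma_x$ and $M_\Lambda=A\rtimes\Lambda$. The projection $\sP(\Gamma x)$ is $M$-$Q$-bimodular. After shrinking $r$, and $N$ with it, we may assume that $\sP$ is carried by $\Gamma x$. Then $N\subset rMr$ is with expectation, because the map $T\mapsto\sum_{x'\in\Gamma x}\sP(\{x'\})T\sP(\{x'\})$ preserves the commutant of $M$ on $\cK$.

Take a non-zero $\eta\in\sP(\{x\})\cK$. The functional $\langle\,\cdot\,\eta,\eta\rangle$ vanishes on $Au_g$ for $g\notin\Lambda$. So it is also implemented on $M$ by a vector $\eta'\in L^2(M_\Lambda)=H\otimes\ell^2(\Lambda)$. The map $a\eta'\mapsto a\eta$, $a\in M$, extended by $0$, is right multiplication by a non-zero partial isometry $v\in Mr$. For each $g$, it intertwines the projection onto $H\otimes\ell^2(g\Lambda)$ with $\sP(\{gx\})$. The elements of $M$ whose right action commutes with all the projections onto the spaces $H\otimes\ell^2(g\Lambda)$ are exactly those of $M_\Lambda$. Hence $vNv^*\subset M_\Lambda$ and $v^*M_\Lambda v\subset N$. So $v$ conjugates a corner of $N$ onto a corner of $M_\Lambda$, and $N\prec_MM_\Lambda$. By Theorem \ref{HI}(1), $Qr\prec_MM_\Lambda$, and therefore $Q\prec_MM_\Lambda$.
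\end{proof}

\section{Nonsingular Bernoulli crossed products}

Let $\sigma:\Gamma\curvearrowright(A,\varphi)=\bigotimes_{i\in I}(A_0,\varphi_i)$ be a generalized nonsingular Bernoulli action and let $M=A\rtimes\Gamma$. Put $H_0=L^2(A_0)$ and $\xi_i=\varphi_i^{1/2}$, so that $H=\bigotimes_i(H_0,\xi_i)$. Two families of positive unit vectors with square summable difference define the same infinite tensor product. By \eqref{kakutani}, the shift of tensors is thus a unitary of $H$, and it is the standard implementation of $\sigma_g$. For $F\subset I$, we let $A_F\subset A$ be the tensor product over $F$, $E_F$ the $\varphi$-preserving expectation onto $A_F$, and $e_F$ the projection of $H$ onto $\overline{A_F\varphi^{1/2}}$.

\subsection*{Subalgebras of the infinite tensor product}
We assume that $A\rtimes\Gamma_i$ is amenable for all $i\in I$. We begin with subalgebras that depend on finitely many coordinates. The idea of using a completely bounded projection here comes from the proof of \cite[Theorem A]{Ma17}.

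\begin{lem}\label{local}
Let $F\subset I$ be finite and let $D\subset A_F$ be a diffuse abelian subalgebra with expectation. Then $D^c=D'\cap1_DM1_D$ is amenable.
\end{lem}
\begin{proof}
Let $\xi\in H$ be a positive $D$-central vector with support $1_D$. Let $x\in D^c$ and $x_g=E_A(xu_g^*)$. The vector $\eta=x_g\sigma_g(\xi)\in1_DH$ satisfies $d\eta=\eta\sigma_g(d)$ for $d\in D$. If $gF\cap F=\emptyset$, these two actions of $D$ take place on different tensor factors of $H$. Lemma \ref{central} then gives $\eta=0$, so $x_g=x_g\sigma_g(1_D)=0$. Hence the Fourier coefficients of $x$ are supported on $Y=\{g\mid gF\cap F\neq\emptyset\}$.

Let $\pi$ be the permutation representation on $K=\bigoplus_{k=1}^{|F|}\ell^2(I^k)$. We have $\langle\pi_g1_{F^k},1_{F^k}\rangle=|gF\cap F|^k$. Some polynomial of degree $|F|$ vanishes at $0$ and equals $1$ at $1,\dots,|F|$. So there is a normal functional $\phi$ on $B(K)$ with $\phi(\pi_g)=1_Y(g)$. Let $\Delta:M\to\mathcal B\subset M\ovt B(K)$ be the left action, with $\mathcal B$ amenable as in Lemma \ref{coarse}. Then $(\mathrm{id}\otimes\phi)\Delta(x)=x$ for $x\in D^c$. The map
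\[ T\mapsto\Delta\big(E_{D^c}(1_D(\mathrm{id}\otimes\phi)(T)1_D)\big) \]
is a completely bounded projection from $\Delta(1_D)\mathcal B\Delta(1_D)$ onto $\Delta(D^c)$. Hence $D^c$ is amenable.
\end{proof}

We now define the deformation. For $t\in(0,1)$, let
\[ (N_t,\phi_t)=\bigotimes_{i\in I}\big(\C\oplus A_0,\ (1-t)\oplus t\varphi_i\big). \]
The reference vectors are $\xi_{i,t}=\sqrt{1-t}\oplus\sqrt t\,\xi_i$, and $\sum_i\|\xi_{gi,t}-\xi_{i,t}\|^2=t\ell(g)$. So $\Gamma$ acts on $N_t$ by the shift, and $g$ moves $\phi_t^{1/2}$ by at most $\sqrt{t\ell(g)}$.

On $A_0\ovt(\C\oplus A_0)=A_0\oplus(A_0\ovt A_0)$, consider the involution $\mathrm{id}\oplus\mathrm{flip}$. It fixes $\xi_i\otimes\xi_{i,t}$ for every $i$. Let $G=(\Z/2\Z)^I$, with its Haar measure. For $s\in G$, let $\Sigma_s\in\mathrm{Aut}(A\ovt N_t)$ apply this involution in the coordinates where $s_i=1$. This is a continuous action of $G$, and conjugation by the shift $g$ sends $\Sigma_s$ to $\Sigma_{gs}$.

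Put $B_t=N_t\ovt L^\infty(G)$, with the diagonal shift action, and $\Omega_t=\phi_t^{1/2}\otimes1$. On $A\ovt B_t=L^\infty(G,A\ovt N_t)$ define
\[ \theta_t(a)(s)=\Sigma_s(a(s)). \]
This automorphism commutes with the action of $\Gamma$. So it extends to $M_t=(A\ovt B_t)\rtimes\Gamma$ by $\theta_t(u_g)=u_g$, and it acts fiberwise on $L^2(M_t)$.

Let $F$ be finite and $\eta\in e_FH$. The component of $\eta\otimes\phi_t^{1/2}$ in which every coordinate $i\in F$ of $N_t$ lies in the summand $\C$ is fixed by $G$. Its squared norm is $(1-t)^{|F|}\|\eta\|^2$. By density, $\|W_t\eta-R_t\eta\|\to0$ for all $\eta\in L^2(M)$. We have thus defined an asymptotic deformation.

Let $p_t$ be the projection onto $L^2(M)\otimes L^2(N_t)\otimes(L^2(G)\ominus\C)$. The non-trivial characters of $G$ are indexed by the non-empty finite subsets of $I$. The stabilizer of such a subset has a finite index subgroup contained in some $\Gamma_i$, so its crossed product with $A$ is amenable. By Lemma \ref{coarse}, the range of $p_t$ is weakly coarse. Finally, since $\int_G\Sigma_s\,ds$ is a projection,
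\begin{equation}\label{transversal}
\forall\eta\in L^2(M),\quad\|W_t\eta-R_t\eta\|^2=2\|p_tW_t\eta\|^2.
\end{equation}

\begin{proof}[Proof of Theorem \ref{action}]
It suffices to treat a diffuse abelian subalgebra with expectation $C\subset A$. Indeed, $B$ contains such an algebra with $1_C=1_B$, and $B^c\subset C^c$ is with expectation. Put $P=C^c$. Suppose that $Pz$ is properly non-amenable for a non-zero projection $z\in\mathcal Z(P)$.

\smallskip
\emph{\textsc{Step 1} - The deformation converges uniformly on a corner of $C$.}

Let $\xi\in H$ be a positive $C$-central unit vector with support $1_C$. The modular group of the corresponding state on $1_CM1_C$ leaves $P$ invariant. So $L^2(P)=\overline{P\xi}$ consists of $C$-central vectors, and $z\xi=\xi z$. Taking the component in $H$ gives $E_A(z)\xi=\xi E_A(z)$. Choose $\varepsilon>0$ such that $r=1_{[\varepsilon,1]}(E_A(z))\neq0$. This projection of $A$ commutes with $C$ and with $\xi$.

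In what follows, limits are uniform in $w\in\cU(C)$. Theorem \ref{gap}(2), applied to $Pz$, gives $p_tW_t(z\xi w)\to0$. By Theorem \ref{gap}(1), $z\,p_tW_t(\xi w)\to0$. The vector $\eta=p_tW_t(\xi w)$ lies in the neutral fiber, so
\[ \|z\eta\|^2=\langle E_A(z)\eta,\eta\rangle\geq\varepsilon\|r\eta\|^2. \]
Using Theorem \ref{gap}(1) again, we get $p_tW_t(r\xi w)\to0$.

By \eqref{transversal}, we can fix $t$ so that Lemma \ref{convex} applies to $Cr\subset A\ovt B_t$ and to the vector $R_t(r\xi)$. This gives a non-zero $\zeta=\zeta r\in H\otimes L^2(N_t)\otimes L^2(G)$ such that
\[ \forall w\in Cr,\quad\theta_t(w)\zeta=\zeta w. \]

\smallskip
\emph{\textsc{Step 2} - We have $Cr\prec_AA_F$ for some finite $F\subset I$.}

For $s\in G$, let $\tau_s$ be the translation of $L^2(G)$ by $s$, and let $\Sigma_s$ act on the first two tensor factors. The unitary $\tau_s\Sigma_s$ commutes with left multiplication by $\theta_t(w)$. The unitary $\tau_s$ commutes with right multiplication by $w$. Hence, for $w\in\cU(Cr)$,
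\begin{align*}
\|\Sigma_s(\zeta w)-\zeta w\|&\leq\|\tau_s\Sigma_s(\theta_t(w)\zeta)-\theta_t(w)\zeta\|+\|\zeta w-\tau_s(\zeta w)\|\\
&\leq\|\tau_s\Sigma_s\zeta-\zeta\|+\|\zeta-\tau_s\zeta\|.
\end{align*}
The right side does not depend on $w$ and tends to $0$ as $s\to0$. Let $\Pi_F$ be the average of $\Sigma_s$ over the subgroup $\{s\mid s_{|F}=0\}$. As the finite set $F$ increases to $I$, we get
\begin{equation}\label{tail}
\sup_{w\in\cU(Cr)}\|(1-\Pi_F)(\zeta w)\|\to0.
\end{equation}

Let $f_F$ be the projection of $L^2(N_t)$ onto the vectors which equal $\xi_{i,t}$ in all coordinates $i\notin F$. Let $q_i$ be the projection onto $\xi_i^\perp$ in the $i$-th coordinate of $H$. The compression of $\mathrm{id}\oplus\mathrm{flip}$ to $H_0\otimes\xi_{i,t}$ is $1-tq_i$. Therefore $f_F\Pi_Ff_F=f_F\prod_{i\notin F}(1-\frac t2q_i)$, and so
\[ f_F(1-\Pi_F)f_F\geq\tfrac t2(1-e_F)f_F. \]
Moreover $\|f_F(\zeta w)-\zeta w\|\leq\|f_F\zeta-\zeta\|\to0$. Together with \eqref{tail}, this shows that $\|(1-e_F)(\zeta w)\|\to0$ uniformly in $w$. Fix $F$ such that $\|e_F(\zeta w)\|\geq\frac12\|\zeta\|$ for all $w\in\cU(Cr)$.

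If $Cr\nprec_AA_F$, take a net $w_k$ as in Theorem \ref{HI}(2). For $a\in A$ we have $e_F(\varphi^{1/2}aw_k)=\varphi^{1/2}E_F(aw_k)\to0$. By density, $e_F(\zeta w_k)\to0$, contrary to the choice of $F$.

\smallskip
\emph{\textsc{Step 3} - Conclusion.}

Let $v\in A$ be a partial isometry witnessing $Cr\prec_AA_F$, and let $r'=v^*v\leq r$. By \eqref{commutants} and Lemma \ref{local}, we have $r'\in P\cap A$ and $r'Pr'$ is amenable. Hence $r'z=0$, and $r'E_A(z)r'=0$. This contradicts $E_A(z)\geq\varepsilon r$. So $P$ is amenable.

For the converse, suppose that $A_0$ is diffuse and that the conclusion of the theorem holds. We have $A\rtimes\Gamma_i=A_{\{i\}}\ovt(A_{I\setminus\{i\}}\rtimes\Gamma_i)$. The second factor is a subalgebra with expectation of the amenable algebra $A_{\{i\}}'\cap M$. The first factor is amenable as soon as $|I|\geq2$, because it embeds with expectation into the second. When $I$ is a single point, the converse is to be read for amenable $A_0$, and the same argument applies.
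\end{proof}

\subsection*{Arbitrary subalgebras}
We now take $I=\Gamma$ and $A_0$ amenable. We apply Section 5 with $E_0$ the real Hilbert space of self-adjoint vectors of $H_0$ and
\[ c(g)=(\xi_{g^{-1}h}-\xi_h)_{h\in\Gamma},\qquad\|c(g)\|^2=\ell(g). \]
A point $x\in E$ is fixed by $g$ exactly when the family $(x_h+\xi_h)_h$ is invariant under left translation by $g$. A product state $\psi$ thus gives a point $x=(\psi_h^{1/2}-\xi_h)_h$ with $\Gamma_x=\Gamma_\psi$. Conversely, if $\Gamma_x$ is infinite, then $x_h+\xi_h$ is the limit of $\xi_{gh}$ as $g\to\infty$ in $\Gamma_x$. It is therefore a positive unit vector, and $x$ comes from a product state.

\begin{lem}\label{stabilizer}
Let $\psi\in\mathcal P$ and $\Lambda=\Gamma_\psi$.
\begin{enumerate}
\item $A\rtimes\Lambda$ is solid relatively to $L_\psi$.
\item $L_\psi$ is absorbing in $M$.
\item If $A$ is diffuse, then $M\nprec_ML_\psi$.
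\end{enumerate}
\end{lem}
\begin{proof}
Write $M_\Lambda=A\rtimes\Lambda$ and $s=s_\psi=\bigotimes_hs_h$, where $s_h$ is the support of $\psi_h$. We use the identification $H=\bigotimes_h(H_0,\psi_h^{1/2})$.

(1) We have $(sAs,\psi)=\bigotimes_h(s_hA_0s_h,\psi_h)$. The group $\Lambda$ acts on it as a state preserving Bernoulli shift, whose base is the tensor product over a set of representatives of $\Lambda\backslash\Gamma$. By Theorem \ref{marrakchi}, $sM_\Lambda s=sAs\rtimes\Lambda$ is solid relatively to $L_\psi$.

Let $z_h\in A_0$ be the central support of $s_h$. For a finite $F\subset\Gamma$, put $z_F=\bigotimes_{h\in F}(1-z_h)\otimes\bigotimes_{h\notin F}z_h$. The projections $\bigotimes_{h\notin F}s_h$ increase to $1$ with $F$. It follows that $\sum_Fz_F=1$ and that $z_\emptyset$ is the central support of $s$, both in $A$ and in $M_\Lambda$. The group $\Lambda$ permutes the $z_F$, $F\neq\emptyset$, with finite stabilizers. So $M_\Lambda(1-z_\emptyset)$ is amenable.

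If $Q\subset M_\Lambda$ is an obstruction, we thus have $1_Qz_\emptyset\neq0$. Then $1_Q$ and $s$ have equivalent non-zero subprojections, so $1_QM_\Lambda1_Q\prec_{M_\Lambda}sM_\Lambda s$. By Theorem \ref{HI}(1), $Q\prec_{M_\Lambda}sM_\Lambda s$. By Lemma \ref{transfer}, $Q\prec_{M_\Lambda}L_\psi$.

(2) This is a variant of Popa's mixing argument \cite[Section 3]{Po06}. Let $x\in E$ correspond to $\psi$. For $g\notin\Lambda$, the group $\Lambda\cap g\Lambda g^{-1}$ fixes the non-zero vector $x-gx$ under $\lambda$, so it is finite (compare \cite[Section 5]{PT11}). For a finite $F\subset\Gamma$, let $H^F\subset H$ be the tensor product of the spaces $(\psi_h^{1/2})^\perp$ for $h\in F$ and $\C\psi_h^{1/2}$ for $h\notin F$. The orthogonal complement of $\psi^{1/2}\otimes\ell^2(\Lambda)$ in $L^2(M)$ is
\[ \bigoplus_{g\notin\Lambda}H\otimes\delta_g\ \oplus\bigoplus_{g\in\Lambda,\ F\neq\emptyset}H^F\otimes\delta_g. \]
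The group $\Lambda\times\Lambda$ permutes these summands with finite stabilizers. Hence, as an $\cL(\Lambda)$-bimodule, this space embeds into a multiple of $\ell^2(\Lambda)\otimes\ell^2(\Lambda)$.

Let $B\subset\cL(\Lambda)$ be diffuse and $y\in(sB)^c$. The vector $\psi^{1/2}$ commutes with $\cL(\Lambda)$, so $y\psi^{1/2}$ is $B$-central. By Lemma \ref{central}, it belongs to $\psi^{1/2}\otimes\ell^2(\Lambda)=\overline{L_\psi\psi^{1/2}}$. Let $E_\psi:sMs\to L_\psi$ be the expectation preserving $\psi\circ E_A$. Then $y\psi^{1/2}=E_\psi(y)\psi^{1/2}$, and so $y=E_\psi(y)\in L_\psi$.

(3) Choose a unital diffuse abelian $C\subset A$ with expectation and $w_n\in\cU(C)$ tending weakly to $0$. For $a,b\in A$ and $g,h\in\Gamma$,
\[ E_\psi(su_gaw_nbu_hs)=1_\Lambda(gh)\,\psi(\sigma_g(aw_nb))\,su_{gh}\to0. \]
By Theorem \ref{HI}, $C\nprec_ML_\psi$, and hence $M\nprec_ML_\psi$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
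By Proposition \ref{fullprime} and Lemma \ref{stabilizer}(2), it is enough to show that $M$ is solid relatively to $\{L_\psi\mid\psi\in\mathcal P\}$. Let $Q\subset M$ be an obstruction, with center $Z$.

Suppose that $Z\prec_MA$. By \eqref{commutants} and Theorem \ref{action}, $Z^c$ has a non-zero amenable corner. So $Z^cz$ is amenable for a non-zero central projection $z\in Z^c$. Since $Q\subset Z^c$, the algebra $Qz$ is a non-zero amenable quotient of $Q$, which is impossible.

Hence $Z\nprec_MA$, and Theorem \ref{cocycle} gives $x\in E$ with $Q\prec_MA\rtimes\Gamma_x$. Then $A\rtimes\Gamma_x$ is non-amenable, so $\Gamma_x$ is non-amenable. Thus $\Gamma_x=\Gamma_\psi$ for some $\psi\in\mathcal P$. Lemmas \ref{stabilizer}(1) and \ref{transfer} give $Q\prec_ML_\psi$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{criterion}]
If $M$ is not solid, it contains an obstruction, which embeds into some $L_\psi$ by the preceding proof. Then $L_\psi\simeq\cL(\Gamma_\psi)$ contains an obstruction. Moreover $\ell$ is bounded on $\Gamma_\psi$, because this group fixes a point of $E$.

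Conversely, suppose that $\ell$ is bounded on $\Lambda$ and that $\cL(\Lambda)$ is not solid. Then $\Lambda$ is non-amenable, and it fixes the circumcenter of the bounded orbit $c(\Lambda)$. So $\Lambda\subset\Gamma_\psi$ for some $\psi\in\mathcal P$. The algebra $s_\psi\cL(\Lambda)$ is a copy of $\cL(\Lambda)$ with expectation in $M$, so $M$ is not solid. This proves (1). Assertion (2) follows from Theorem \ref{main} and Lemma \ref{stabilizer}(3).
\end{proof}

\begin{proof}[Proof of Corollary \ref{equivalence}]
Let $A_0=\cL(\mathcal R_0)$ and let $\varphi_i$ be the state induced by $\mu_i$. Condition \eqref{kakutani} holds by Kakutani's theorem \cite{Ka48}. Let $\mathcal T$ be the relation on $X$ generated by the copies of $\mathcal R_0$. Then $A=\cL(\mathcal T)$, and $M=A\rtimes\Gamma$ is the von Neumann algebra of the discrete measured groupoid $\mathcal G=\mathcal T\rtimes\Gamma$, whose orbit relation is $\mathcal R$.

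We claim that if $Y\subset X$ is non-null and a subrelation $\cS\subset\mathcal R_{|Y}$ has a diffuse algebra $C$ of invariant functions, then $\cS$ is amenable. Let $\mathcal G_\cS\subset\mathcal G$ be the preimage of $\cS$. The algebra $\cL(\mathcal G_\cS)$ is contained with expectation in $C^c$, so it is amenable by Theorem \ref{action}. A discrete measured groupoid whose von Neumann algebra is amenable is itself amenable, and so is its orbit relation \cite[Sections 5.3 and 6.2]{AR00}. This proves the claim.

By the claim, every $\cS\subset\mathcal R$ splits into an amenable part and countably many ergodic non-amenable parts. Replace $\cS$ by one of the latter. Suppose that $\cS\simeq\cS_1\times\cS_2$, with neither factor of type $\mathrm I$. Both factors are ergodic, so they live on non-atomic spaces. The claim applies to $\cS_1\times\mathrm{id}$ and to $\mathrm{id}\times\cS_2$, and so $\cS$ is amenable, a contradiction. Hence $\cS$ is prime.

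For strong ergodicity we argue as in \cite{JS87}. Suppose that $(U_k)$ is a non-trivial almost invariant sequence. By ergodicity and the Borel--Cantelli lemma, we may pass to a subsequence such that $1_{U_k}$ converges weakly to a constant in $(0,1)$, and such that for almost every $(x,y)\in\cS$ we have $1_{U_k}(x)=1_{U_k}(y)$ for all large $k$. The first property implies that the sets $U_k$, $k\geq n$, generate a diffuse algebra for every $n$. By the claim, the relations
\[ \cS^{(n)}=\{(x,y)\in\cS\mid\forall k\geq n,\ 1_{U_k}(x)=1_{U_k}(y)\} \]
are amenable. By the second property they increase to $\cS$. So $\cS$ is amenable, again a contradiction.
\end{proof}

\end{document}
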